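# Two-dimensional and spherical Artin groups that are not CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a two-dimensional Artin group on ten generators that does not act geometrically on a CAT(0) space of any dimension. Thus the metric systolicity theorem of Huang and Osajda cannot be upgraded to CAT(0). We prove that the spherical Artin groups of types $D_n$ ($n\ge4$), $E_6$, $E_7$ and $E_8$ are not CAT(0) either. We also determine which mapping class groups of closed or punctured surfaces are CAT(0). The five-punctured sphere gives a group that is virtually CAT(0) but not CAT(0).

## 1. Introduction

A group is *CAT(0)* if it acts geometrically (properly, cocompactly and by isometries) on a proper CAT(0) space. Charney asked which Artin groups are CAT(0) [Cha, Problem 4], and it was conjectured that all are [Hae, Conjecture 1.1].

We describe Artin groups by defining graphs. An edge labelled $m$ imposes the braid relation of length $m$, and a missing edge imposes no relation. The group has cohomological dimension at most two exactly when the labels of each triangle satisfy $1/p+1/q+1/r\le1$ [CD].

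Huang and Osajda [HO] proved that two-dimensional Artin groups are *metrically systolic*. In particular, they act geometrically on complexes in which every loop bounds a CAT(0) disc diagram. This structure served as a substitute for the conjectured CAT(0) structure.

**Previous results.** The CAT(0) property is known for spherical Artin groups of rank three [Bra], for large type in rank three [BMc1], and when all labels are at least five [Hae], among other cases.

The general conjecture was recently refuted by OpenAI [OAI]. That example has 116 generators, has infinite labels, and contains the 40-strand braid group. It is therefore neither two-dimensional nor spherical.

In those two classes, the known obstructions concern particular kinds of spaces. Brady and Crisp [BC] found two-dimensional Artin groups with no geometric action on a two-dimensional CAT(0) complex. Brady and McCammond [BMc2] showed that the orthoscheme metric fails to be CAT(0) in types $D_4$ and $F_4$.

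**New results.** We show that the conjecture fails in both classes.

**Theorem A.** *Let $\Gamma$ have vertices $c$, $d$ and $a_i$ ($i\in\mathbb Z/8$), and the following edges:*

- *$a_ia_{i+1}$ and $a_ia_{i+4}$, labelled 2;*
- *$ca_i$, labelled 4;*
- *$da_i$ and $dc$, labelled 5.*

*Then $A_\Gamma$ is two-dimensional and is not CAT(0).*

By [HO], this is a torsion-free metrically systolic group that is not CAT(0).

**Theorem B.** *No spherical Artin group with a standard parabolic subgroup of type $D_4$ is CAT(0). In particular, the Artin groups of types $D_n$ ($n\ge4$), $E_6$, $E_7$ and $E_8$ are not CAT(0).*

So Garside groups need not be CAT(0). The group $A(D_4)$ has four standard generators, the least possible for a spherical counterexample.

Let $\mathrm{Mod}(S_{g,n})$ be the orientation-preserving mapping class group of the surface of genus $g$ with $n$ punctures. Let $\mathrm{PMod}$ denote the subgroup fixing each puncture.

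**Theorem C.** *$\mathrm{Mod}(S_{g,n})$ is CAT(0) if and only if either $g=0$ and $n\le4$, or $g=1$ and $n\le2$.*

The new content is the negative answer in genus zero, in genus one, and for the closed surface of genus two. The obstruction of Kapovich and Leeb [KL] in higher genus rules out proper semisimple actions. Such an action does exist for the closed surface of genus two [Bri].

**Corollary D.** *Being CAT(0) is not a commensurability invariant. The group $\mathrm{Mod}(S_{0,5})$ is not CAT(0), but it has a CAT(0) subgroup of index five. There are also torsion-free groups that are virtually CAT(0) but not CAT(0).*

To my knowledge these are the first such examples.

**Method and credit.** Translation characters of centralizers give equations between lengths and angles, an idea used by Gersten [Ger] and Kapovich–Leeb [KL]. Cycles of flat sectors give inequalities. Crisp [Cri] used such cycles for two-dimensional spaces, and [OAI] used a hexagon in $A(\widetilde A_2)$ for spaces of any dimension. Lemma 2.2 is a general form of that obstruction, with a short proof in the Tits boundary.

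We apply it, with all choices of signs, to the pentagons of the five-punctured sphere. One consequence is a dimension-free counterpart of the rigidity theorem of Crisp and Paoluzzi [CP] for the four-strand braid group. For Theorem B we combine this with the structure of quasiflats in mapping class groups.

We do not decide the remaining spherical types, or Artin groups of large type.

## 2. Cycles of commuting elements

Let $G$ act geometrically on a proper CAT(0) space $X$. Write $|g|$ for translation length. An element $g$ of infinite order has an axis, with forward endpoint $g^+\in\partial X$.

The angle metric $\angle$ makes $\partial X$ a CAT(1) space [BH, II.9.13]. In particular, local geodesics of length at most $\pi$ are geodesics. We abbreviate $\angle(g^+,h^+)$ to $\angle(g,h)$.

We use the following standard form of the flat torus theorem [BH, II.6.10, II.7.1], [Rua].

**Fact 2.1.** *Let $A\cong\mathbb Z^k$ be a subgroup of $G$. Its minimal set splits as $\mathrm{Min}(A)=Y_A\times\mathbb E^k$, where $A$ acts trivially on $Y_A$ and as a lattice on $\mathbb E^k$. The normalizer $N(A)$ preserves the splitting. The centralizer $C(A)$ acts on $\mathbb E^k$ by translations, through a homomorphism $\tau_A:C(A)\to\mathbb R^k$. Both $C(A)/A$ and $N(A)/A$ act geometrically on $Y_A$.*

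For commuting $g,h$ put $\langle g,h\rangle=\frac12(|gh|^2-|g|^2-|h|^2)$. This is invariant under simultaneous conjugation. If $g,h\in C(A)$, then

$$\langle g,h\rangle=\langle g,h\rangle_{Y_A}+\tau_A(g)\cdot\tau_A(h).\tag{1}$$

Take $A=\langle g\rangle$, with $g$ of infinite order. We see that $h\mapsto\langle g,h\rangle$ is a homomorphism on $C(g)$. If $h$ also has infinite order, then

$$\langle g,h\rangle=|g||h|\sin\psi(g,h),\qquad\text{where }\ \psi(g,h):=\tfrac\pi2-\angle(g,h).$$

The subset $\partial\mathrm{Min}(g)\subset\partial X$ is the spherical suspension of $\partial Y_g$ [BH, II.9.11]. Suppose each of $h,k$ generates a copy of $\mathbb Z^2$ together with $g$. Then

$$\cos\angle(h,k)=\cos\angle(g,h)\cos\angle(g,k)+\sin\angle(g,h)\sin\angle(g,k)\cos\angle_{Y_g}(h,k).\tag{2}$$

Call a linear or cyclic sequence $(g_i)$ *straight* if consecutive terms generate $\mathbb Z^2$, and no nonzero power of $g_{i-1}$ commutes with a nonzero power of $g_{i+1}$.

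**Lemma 2.2.** *Suppose $G$ has virtual cohomological dimension at most two. For a straight sequence $(g_i)$, the arcs $[g_i^+,g_{i+1}^+]$ concatenate to a local geodesic in $\partial X$. If the sequence is cyclic of length $k$, then*

$$\sum_{i\in\mathbb Z/k}\pm\,\psi(g_i,g_{i+1})\le(k-4)\frac\pi2\tag{3}$$

*for every choice of signs with an even number of minus signs.*

*Proof.* Put $g=g_i$. A finite-index subgroup of $C(g)$ splits as $\langle g\rangle\times H$ [BH, II.6.12]. Then $H$ has virtual cohomological dimension at most one, so it is virtually free by Stallings' theorem. Thus $Y_g$ is Gromov hyperbolic, and distinct points of $\partial Y_g$ make angle $\pi$.

The forward endpoints of $g_{i-1}$ and $g_{i+1}$ in $\partial Y_g$ are distinct. Otherwise these elements would have a common nonzero power modulo $\langle g\rangle$, so some nonzero powers of them would commute. Hence the two meridians from $g^+$ through $g_{i-1}^+$ and $g_{i+1}^+$ form a great circle. This proves the first assertion.

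A closed local geodesic in a CAT(1) space has length at least $2\pi$. Otherwise its two halves would be distinct geodesics of length less than $\pi$ with the same endpoints. This gives (3) with all signs positive. Inverting $g_i$ preserves straightness and changes the signs of two adjacent terms, which gives the other cases. ∎

Two special cases will be used.

- For $k=4$, the allowed sign patterns are closed under negation. So all the signed sums vanish, and all four values of $\psi$ are zero.
- For $k=5$, if one value of $\psi$ is zero, then $\sum|\psi|\le\pi/2$.

## 3. The five-punctured sphere

We use standard facts about Dehn twists from [FM]. Curves are essential, simple and considered up to isotopy. In lengths, pairings and angles we write $\gamma$ for the twist $T_\gamma$. Nonzero powers of twists about intersecting curves never commute.

Each curve in $S_{0,5}$ encloses a pair $ij$ of punctures, called its *type*. The group $P=\mathrm{PMod}(S_{0,5})\cong F_3\rtimes F_2$ has cohomological dimension two. It is transitive on curves of a given type, and on disjoint pairs of given types.

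Suppose $P\le G$, with $G$ as in Lemma 2.2. Then the lengths $|ij|$ and the angles $\psi(ij,kl)$ depend only on types.

A twist of type $ij$ is the full twist on the other three punctures $k,l,m$. By the lantern relation it is a product of twists of types $kl$, $lm$ and $km$, each commuting with it. Pairing with this twist gives

$$|ij|=|kl|\sin\psi(ij,kl)+|lm|\sin\psi(ij,lm)+|km|\sin\psi(ij,km).\tag{4}$$

Next, draw an embedded circle through the punctures in any cyclic order $(i,j,k,l,m)$. The curves surrounding its five arcs form a straight cycle

$$ij,\quad kl,\quad mi,\quad jk,\quad lm.\tag{5}$$

We call it a *pentagon*. It satisfies (3) with right side $\pi/2$.

**Proposition 3.1.** *$\mathrm{Mod}(S_{0,5})$ is not CAT(0).*

*Proof.* In this group all ordered pairs of disjoint curves are equivalent. So there is a single angle $\psi$, and (4) gives $\sin\psi=1/3$. A pentagon gives $\psi\le\pi/10$. But $\sin(\pi/10)<\pi/10<1/3$. ∎

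Let $B_4=\langle\sigma_1,\sigma_2,\sigma_3\rangle$ be the four-strand braid group. Its quotient $\bar B_4$ by its centre is the stabilizer of puncture 5 in $\mathrm{Mod}(S_{0,5})$. Here $\sigma_1^2$ is a twist of type $12$, and $z=(\sigma_1\sigma_2)^3$ is a twist of type $45$.

**Proposition 3.2.** *In every geometric action of $\bar B_4$ on a CAT(0) space,*

$$|z|=3|\sigma_1|,\qquad\angle(\sigma_1,\sigma_2)=\angle(\sigma_1,\sigma_3)=2\pi/3.$$

*Proof.* By symmetry there are only two angles, $\psi=\psi(12,45)$ and $\psi_0=\psi(12,34)$. Equation (4) gives $|45|=3|12|\sin\psi$, so $\psi>0$. It then gives

$$\sin\psi_0=1-6\sin^2\psi.$$

A pentagon has angles $\psi_0,\psi,\psi,\psi,\psi$. Two choices of signs in (3) yield

$$2\psi-\pi/2\le\psi_0\le\pi/2-4\psi.$$

In particular $\psi\le\pi/6$. Taking sines in the right inequality gives

$$1-6\sin^2\psi\le\cos4\psi=1-8\sin^2\psi\cos^2\psi,$$

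so $\psi\ge\pi/6$. Thus $\psi=\pi/6$ and $\psi_0=-\pi/6$, which determines $|z|$ and $\angle(\sigma_1,\sigma_3)$. Finally, the straight sequence $\sigma_1,z,\sigma_2$ traces a geodesic of length $2\pi/3$. ∎

## 4. Proof of Theorem A

The graph spanned by the $a_i$ has no triangles. So each triangle of $\Gamma$ has labels $(2,4,4)$, $(2,5,5)$ or $(4,5,5)$, and $A_\Gamma$ is two-dimensional. Suppose it acts geometrically on a CAT(0) space.

### 4.1. Reduction to a system of inequalities

The odd labels make all standard generators conjugate. Rescale so that they have translation length 1.

Standard parabolic subgroups embed [vdL]. Hence each square $a_i,a_{i+1},a_{i+5},a_{i+4}$ is a straight cycle. Every edge labelled 2 lies in such a square, so

$$\psi(a,b)=0\quad\text{for every edge }ab\text{ labelled }2.$$

For such an edge, $\langle a,b,c\rangle$ is the Artin group of type $\widetilde C_2$. By [All, CC], the assignment

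$$a\mapsto\sigma_1^2,\qquad c\mapsto\sigma_2,\qquad b\mapsto\sigma_3^2$$

identifies it with the subgroup of $\mathrm{Mod}(S_{0,5})$ fixing each of the punctures $1,4,5$. In particular it contains $P$.

Rename these three punctures $x_1,x_2,x_0$ respectively. Call the other two $m,m'$; they are exchanged by $c$. Up to this exchange, the types of curves are

$$C=mm',\qquad A_k=mx_k,\qquad Z_k=\{x_0,x_1,x_2\}\setminus\{x_k\}\qquad(k=0,1,2).$$

The elements $c^2,a,b,(ac)^2,(bc)^2$ are twists of types $C,A_1,A_2,Z_1,Z_2$. Thus $|C|=2$, $|A_1|=|A_2|=1$ and $\psi(A_1,A_2)=0$. For $k=0,1,2$ and $j=1,2$, put

$$y=|A_0|,\quad z_k=|Z_k|,\quad u_k=\psi(C,Z_k),\quad v_k=\psi(A_k,Z_k),\quad w_j=\psi(A_j,A_0).$$

The lengths are positive, and the angles lie in $(-\pi/2,\pi/2)$.

If $m,m'$ are adjacent in the cyclic order, the pentagon (5) has angles $u_k,v_k,\psi(A_k,A_l),v_l,u_l$, and every pair $k\ne l$ occurs. Otherwise it has angles $0,w_1,w_2,v_k,v_k$ in some order, and every $k$ occurs.

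In particular $|u_1|+|v_1|+|u_2|+|v_2|\le\pi/2$. So the numbers

$$s_i=|\psi(c,(a_ic)^2)|+|\psi(a_i,(a_ic)^2)|$$

cannot exceed $\pi/4$ at both ends of an edge labelled 2. The cycle $a_0a_1a_2a_3a_4$ has odd length, so it has an edge with both numbers at most $\pi/4$. Choose $ab$ to be this edge.

Write $U=u_0$ and $V=v_0$. For $j=1,2$, equations (4) become

$$z_j=2(\sin u_j+\sin v_j),\qquad 1=z_j\sin v_j+y\sin w_j,\tag{E1}$$

$$z_0=2(\sin U+y\sin V),\qquad y=z_0\sin V+\sin w_1+\sin w_2,\tag{E2}$$

$$2=z_0\sin U+z_1\sin u_1+z_2\sin u_2.\tag{E3}$$

Our choice of edge and the pentagons give

$$|u_j|+|v_j|\le\pi/4,\tag{I1}$$

$$|w_1|+|w_2|+2\max(|v_1|,|v_2|,|V|)\le\pi/2,\tag{I2}$$

$$U+V+w_j+u_j+v_j\le\pi/2.\tag{I3}$$

### 4.2. The system has no solution

Put

$$D_j=1-z_j\sin v_j,\qquad N_j=1-z_j\sin u_j,\qquad\varepsilon_j=\pi/4-u_j-v_j.$$

Let $D=D_1+D_2$, $N=N_1+N_2$ and $\varepsilon=(\varepsilon_1+\varepsilon_2)/2$. We will obtain incompatible bounds on $D+N$. They involve the function

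$$h(t)=\tan t-\sin^2t,$$

which increases strictly from $0$ to $1/2$ on $[0,\pi/4]$, and the constant $\kappa=2\sqrt2-2<1$.

**Step 1: estimates for one index.** We claim that

$$D_j\ge1-\sin2|v_j|\ge0,\qquad N_j\ge0,\tag{6}$$

$$D_j\ge\sqrt2\sin\varepsilon_j,\tag{7}$$

$$D_j+N_j\ge1+\tfrac4\pi\varepsilon_j-\kappa\,h(|v_j|).\tag{8}$$

Drop the index on $u,v,z$ and put $\theta=u+v$. Since $z>0$, we have $0<\theta\le\pi/4$. By (I1),

$$\sqrt2\sin|u|\le\cos v-\sin|v|.\tag{9}$$

Hence $z\le2\cos v$, which gives the bound on $D_j$ in (6). The bound on $N_j$ is symmetric.

Since $\cos2v\ge0$, we have $\sin(2v-\theta/2)\le\cos(\theta/2)$. Therefore

$$z\sin v=2\sin\tfrac\theta2\left(\sin\tfrac\theta2+\sin(2v-\tfrac\theta2)\right)\le1-\cos\theta+\sin\theta,$$

which is (7).

For (8), use the identity

$$\sin^2(u+v)=\sin^2u+\sin^2v+2\sin u\sin v\cos(u+v).\tag{10}$$

It gives

$$D_j+N_j=2-z^2/2=1+\sin2\varepsilon_j-4(1-\cos\theta)\sin u\sin v.$$

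Here $\sin2\varepsilon_j\ge4\varepsilon_j/\pi$ and $4(1-\cos\theta)\le\sqrt2\kappa$. By (9),

$$\sqrt2\,|\sin u\sin v|\le\sin|v|\,(\cos v-\sin|v|)\le h(|v|).$$

This proves (8).

**Step 2: signs and the lower bound.** We have $y\sin w_j=D_j$ and $z_0\sin U=N$. So $w_j\ge0$ and $U\ge0$. Put

$$w=\tfrac12(w_1+w_2),\qquad\rho=\pi/4-w,\qquad W=\sin w_1+\sin w_2\le2\sin w.$$

By (I2), the numbers $|v_1|,|v_2|,|V|$ are at most $\rho$. So (6) gives

$$yW=D\ge2(1-\sin2\rho)=4\sin^2w\ge W^2.$$

Hence $y\ge W$, and (E2) gives $V\ge0$. Summing (8), we obtain

$$D+N\ge2+\tfrac8\pi\varepsilon-2\kappa\,h(\rho)>0.\tag{11}$$

**Step 3: the excess angle.** Put $t=U+V$ and $e=\max(0,t-\rho)$. By (I3),

$$-\pi/4\le t+w_j-\pi/4\le\varepsilon_j<\pi/4.$$

Averaging over $j$ gives $e\le\varepsilon$. Taking sines and using (7) gives

$$\sin(t+w_j-\pi/4)\le y\sin w_j/\sqrt2.$$

Sum over $j$ and divide by $2\cos\frac{w_1-w_2}2$. This yields

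$$\sin e\le y\sin w/\sqrt2.\tag{12}$$

**Step 4: $y\cos V\le\sqrt2$.** Put $\varphi=\pi/4-V$. Then $w\le\varphi\le\pi/4$ and $U\le\varphi-w+e$.

If $\varphi=0$, then $w=0$, so $e=0$ by (12), and $U=0$. This gives $D=N=0$, contrary to (11). So $\varphi>0$.

Eliminating $z_0$ from (E2) gives $y\sin2\varphi=2\sin U\sin V+W$. Since $\sin V\le\cos\varphi$, we also have

$$\sin V\sin(\varphi-w)\le(\varphi-w)\cos\varphi\le\sin\varphi-\sin w.$$

Together with (12), these give

$$y\sin\varphi\cos\varphi\le\sin V\big(\sin(\varphi-w)+\sin e\big)+\sin w\le\sin\varphi+\frac{y\sin V\sin\varphi}{\sqrt2}.$$

Divide by $\sin\varphi$ and substitute $\cos\varphi=(\cos V+\sin V)/\sqrt2$. The claim follows.

**Step 5: the upper bound.** By Step 4 and $V\le\rho$,

$$D=yW\le\frac{2\sqrt2\sin w}{\cos\rho}=2-2\tan\rho.\tag{13}$$

Also $N=z_0\sin U\le2\sin^2U+2\sqrt2\sin U\tan V$. By (10),

$$N-2\sin^2t\le2\sin V\left[\sqrt2\sin U(\sec V-1)-\sin V\right]+4\sin U\sin V\left(\cos\tfrac\pi4-\cos t\right).$$

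The square bracket is nonpositive. Indeed, the convex function $\sqrt2(\sec V-1)-\sin V$ is nonpositive at both $0$ and $\pi/4$.

We claim that the last term is at most $e/2$. This is clear if $t\le\pi/4$. Otherwise, (12) and Step 4 give

$$\tfrac{2\sqrt2}\pi e\le\sin e\le\sqrt2\,w.$$

Hence $t-\pi/4\le e-w\le(1-2/\pi)e\le0.37e$, and in particular $t<1.08$. So the last term is at most $t^2(t-\pi/4)\le e/2$.

Since $t\le\rho+e$, we have $2\sin^2t\le2\sin^2\rho+2e$. Thus $N\le2\sin^2\rho+\frac52e$. Adding (13),

$$D+N\le2-2h(\rho)+\tfrac52\varepsilon.\tag{14}$$

**Conclusion.** Comparing (11) and (14) gives

$$\left(\tfrac8\pi-\tfrac52\right)\varepsilon+2(1-\kappa)h(\rho)\le0.$$

Both coefficients are positive, so $\varepsilon=\rho=0$. Then $U=V=0$, and (E2) gives $z_0=0$. This contradiction proves Theorem A. ∎

## 5. Proof of Theorem B

### 5.1. Excluding a flat

We need three published results.

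**(a)** Let $Y$ be a proper CAT(0) space with cocompact isometry group and no 3-dimensional flat. Then compact subsets of its Tits boundary have topological dimension at most one [Kle, Theorems A and C].

**(b)** In a proper CAT(0) space, an isometrically embedded unit circle in the Tits boundary bounds either a unit hemisphere in the boundary or a flat plane in the space [Lee, Proposition 2.1].

**(c)** There is no quasi-isometric embedding of $\mathbb R^3$ in $\mathrm{Mod}(S_{0,5})$ [BM]. Every quasi-isometrically embedded $\mathbb R^2$ lies in a bounded neighbourhood of a finite union of curve stabilizers.

The last statement follows from [BHS, Theorem A], which places such a plane at finite Hausdorff distance from finitely many standard orthants. Each orthant lies in the product region of a proper subsurface, hence near the stabilizer of a boundary curve.

**Lemma 5.1.** *Let $P=\mathrm{PMod}(S_{0,5})$ act geometrically on a CAT(0) space $Y$. Let $\gamma_0,\dots,\gamma_4$ be a path in the curve graph such that $\gamma_0$ and $\gamma_4$ fill. Suppose that $\angle(\gamma_i,\beta)=\pi/3$ whenever $i\in\{0,2,4\}$ and $\beta$ is adjacent to $\gamma_i$. Then $\angle(\gamma_0,\gamma_4)>2\pi/3$.*

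*Proof.* The path does not backtrack, since its ends fill. So it is straight, and it traces a local geodesic of length $4\pi/3$ in $\partial Y$. In particular

$$\angle(\gamma_0,\gamma_3)=\angle(\gamma_1,\gamma_4)=\pi.$$

The triangle inequality gives $\angle(\gamma_0,\gamma_4)\ge2\pi/3$. Suppose equality holds, and let $I=[\gamma_0^+,\gamma_4^+]$.

The paths $\gamma_3^+\gamma_4^+\gamma_0^+$ and $\gamma_4^+\gamma_0^+\gamma_1^+$ then have length $\pi$, so they are geodesics. Thus $I$ completes our path to a closed local geodesic of length $2\pi$, which is an isometrically embedded circle. By (a), (b) and (c), this circle bounds a flat plane.

Put $B_\beta=\partial\mathrm{Min}(T_\beta)$. The stabilizer of $\beta$ is $C(T_\beta)$, and it acts cocompactly on $\mathrm{Min}(T_\beta)$. By (c), each ray in our flat returns unboundedly often to a fixed neighbourhood of one of finitely many sets $\mathrm{Min}(T_\beta)$. By convexity it stays a bounded distance from that set. So finitely many sets $B_\beta$ cover $I$. Each nonempty intersection $I\cap B_\beta$ is a closed interval.

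In a proper action, the intersection of bounded neighbourhoods of two subgroup orbits lies in a bounded neighbourhood of an orbit of the intersection. Applied to the stabilizers of distinct curves $\beta,\gamma$, this describes $B_\beta\cap B_\gamma$:

- If the curves fill, it is empty.
- If they intersect and are both disjoint from a curve $\beta'$, it consists of the two endpoints $\beta'^{\pm}$ of an axis of $T_{\beta'}$.
- If they are disjoint, it is the circle bounding a flat for $\langle T_\beta,T_\gamma\rangle$.

Write $I\cap B_{\gamma_0}=[\gamma_0^+,x]$. By the first case, $x\ne\gamma_4^+$. So some $B_\beta$ with $\beta\ne\gamma_0$ contains a nondegenerate subarc of $I$ that starts at $x$ and leaves $B_{\gamma_0}$.

We claim that $x=\beta'^{\pm}$ for some curve $\beta'$ adjacent to $\gamma_0$. If $\beta$ intersects $\gamma_0$, this is the second case above. Otherwise $B_\beta\cap B_{\gamma_0}$ is a union of two meridians of $B_\beta$. Since $B_\beta$ is the suspension of a discrete set, an arc can leave these meridians only at a pole $\beta^\pm$. This proves the claim.

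By hypothesis, $\angle(\gamma_0^+,x)\ge\pi/3$. So the midpoint of $I$ lies in $B_{\gamma_0}$. By symmetry it also lies in $B_{\gamma_4}$. This is impossible, because $\gamma_0$ and $\gamma_4$ fill. ∎

### 5.2. Type $D_4$

There are isomorphisms

$$\mathrm{PMod}(S_{1,2})\cong\bar B_4,\qquad\mathrm{PMod}(S_{1,3})\cong A(D_4)/Z(A(D_4)),$$

under which the standard generators are twists about nonseparating curves [LP, Sor]. By Fact 2.1, the next proposition implies that $A(D_4)$ is not CAT(0).

**Proposition 5.2.** *$\mathrm{PMod}(S_{1,3})$ is not CAT(0).*

*Proof.* Suppose it acts geometrically on a CAT(0) space $X$. There are three kinds of curves: nonseparating curves $\alpha$, curves $\delta$ enclosing three punctures, and curves $\eta$ enclosing two punctures. Normalize $|\alpha|=1$, and put

$$d=|\delta|^2/144,\qquad e=|\eta|^2/144.$$

At first, $e$ may depend on which two punctures $\eta$ encloses.

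*Lengths and angles.* Take $\alpha,\delta,\eta$ pairwise disjoint. Extend $\alpha$ to a chain $\alpha,\beta,\alpha'$ disjoint from $\eta$, with $\delta$ bounding a neighbourhood of $\alpha\cup\beta$. The chain relations are

$$T_\delta=(T_\alpha T_\beta)^6,\qquad T_\eta=(T_\alpha T_\beta T_{\alpha'})^4.$$

A real character takes equal values on twists satisfying the braid relation. Hence

$$\langle\alpha,\delta\rangle=|\delta|^2/12,\qquad\langle\alpha,\eta\rangle=|\eta|^2/12,\qquad\langle\delta,\eta\rangle=|\eta|^2.$$

The group $\mathrm{PMod}(S_{1,2})\cong\bar B_4$ acts geometrically on $Y_\eta$, with $T_\alpha,T_\beta,T_\delta$ acting as $\sigma_1,\sigma_2,z^2$. By (1), the squared lengths of $T_\alpha$ and $T_\delta$ on $Y_\eta$ are $1-e$ and $144(d-e)$. Proposition 3.2 therefore gives

$$4(d-e)=1-e.$$

In particular $e$ is the same for all $\eta$.

The lantern relation expresses $T_\delta$ as a product of three twists of kind $\eta$. Pairing with $T_\delta$ gives $d=3e$. Thus $d=1/3$ and $e=1/9$, so

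$$\cos\angle(\alpha,\delta)=\cos\angle(\delta,\eta)=1/\sqrt3,\qquad\cos\angle(\alpha,\eta)=1/3.$$

Substituting in (2) gives

$$\angle_{Y_\alpha}(\delta,\eta)=\pi/3.\tag{15}$$

Proposition 3.2 also gives $\angle_{Y_\eta}(\alpha,\beta)=2\pi/3$. By (2), $\cos\angle(\alpha,\beta)=\frac19-\frac49=-\frac13$.

Now $\arccos(-1/3)=2\arccos(1/\sqrt3)$. So for any curves $\alpha,\beta$ meeting once, the midpoint of $[\alpha^+,\beta^+]$ is $\delta^+$, where $\delta$ bounds a neighbourhood of $\alpha\cup\beta$.

*A triangle at infinity.* On the flat torus take straight curves $\alpha,\beta,\beta'$ of slopes $\infty,0,1$, with no triple point. They meet pairwise once, and their complement consists of three discs. Put one puncture in each disc. The three curves then fill $S_{1,3}$.

Let $\delta$ and $\delta'$ bound neighbourhoods of $\alpha\cup\beta$ and $\alpha\cup\beta'$.

The triangle $\alpha^+\beta^+\beta'^+$ has perimeter $3\arccos(-1/3)<2\pi$. Its spherical comparison triangle has unit vertices $p_1,p_2,p_3$ with pairwise inner products $-1/3$. Since $(p_1+p_2)\cdot(p_1+p_3)=0$, the CAT(1) inequality for the two midpoints gives $\angle(\delta,\delta')\le\pi/2$. By (2),

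$$\angle_{Y_\alpha}(\delta,\delta')\le2\pi/3.\tag{16}$$

*The contradiction.* Cutting along $\alpha$ gives $S_{0,5}$, with two new punctures $p,q$. The group $P$ has finite index in $C(T_\alpha)/\langle T_\alpha\rangle$, so it acts geometrically on $Y_\alpha$.

The curves $\delta,\delta'$ have type $pq$. They fill $S_{0,5}$, since a curve there that is disjoint from both would be disjoint from $\alpha$, $\beta$ and $\beta'$.

The curves $\beta,\beta'$ become arcs $b,b'$ from $p$ to $q$ that cross once. Their union is a figure eight, so there is a third arc $b''$ from $p$ to $q$ whose interior misses both. Let $\delta''$ surround $b''$.

Two arcs from $p$ to $q$ with disjoint interiors form a circle. One side of it contains at least two of the other three punctures, so some curve of kind $\eta$ misses both arcs. We obtain a path

$$\delta,\ \eta_1,\ \delta'',\ \eta_2,\ \delta'$$

in the curve graph. Every curve adjacent to one of type $pq$ is of kind $\eta$. So by (15), Lemma 5.1 applies, and it contradicts (16). ∎

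### 5.3. Parabolic subgroups

Theorem B now follows from the next lemma. The centralizer computation in its proof is a special case of results of Paris [Par].

**Lemma 5.3.** *If a spherical Artin group $A_S$ is CAT(0), then so is each standard parabolic subgroup.*

*Proof.* By induction it suffices to treat $A_J$, where $J=S\setminus\{s\}$ is nonempty. Let $\Delta$ and $\Delta_J$ be the Garside elements, and write $\Delta=\Delta_Jr$. Every positive word for $r$ begins with $s$, because $\Delta$ is square-free and $\Delta_J$ is right-divisible by every letter of $J$.

We claim that if $g$ and $g^{-1}\Delta_J^2g$ are positive, then $g\in A_J\langle\Delta\rangle$. We induct on the length of $g$, for all such $J$ at once. If $g$ begins with a letter of $J$, remove that letter.

Suppose instead that $g$ begins with $s$. Then $\Delta_J^2g=g(g^{-1}\Delta_J^2g)$ is left-divisible by every generator, hence by $\Delta$. So $r$ left-divides $\Delta_Jg$. It follows that $\Delta_Jg$ is also left-divisible by every generator, so $g=rg'$ with $g'$ positive. The induction hypothesis applies to $g'$ and $\Delta^{-1}J\Delta$, and proves the claim.

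Every element becomes positive after multiplication by a power of the central element $\Delta^2$. So $C(\Delta_J^2)$ contains $A_J\times\langle\Delta^2\rangle$ with index at most two. By Fact 2.1 this product is CAT(0), and then so is its central quotient $A_J$. ∎

## 6. Proofs of Theorem C and Corollary D

**The positive cases.** If $g=0$ and $n\le4$, or $g=1$ and $n\le1$, the group is finite or virtually free. The group $B_4$ is CAT(0) [Bra], so $\bar B_4$ is CAT(0) by Fact 2.1. Hence so is $\mathrm{Mod}(S_{1,2})\cong\bar B_4\times\mathbb Z/2$.

**Genus zero.** Proposition 3.1 treats $n=5$. Let $n\ge6$, and suppose $\mathrm{Mod}(S_{0,n})$ is CAT(0).

Let $T_k$ be the twist about the standard curve enclosing the first $k$ punctures, and put $\mu=\langle\sigma_1^2,\sigma_3^2\rangle$. Viewed from the other side, $T_k$ is a product of $\binom{n-k}2$ twists about pairs of the remaining punctures. So

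$$\langle T_2,T_k\rangle=\binom{n-k}2\mu\qquad(2\le k\le n-2).$$

Taking $k=2$ shows that $\mu>0$.

Let $A=\langle T_4,\dots,T_{n-2}\rangle$. The subgroup $\langle\sigma_1,\sigma_2,\sigma_3\rangle$ maps onto a finite-index copy of $\bar B_4$ in $C(A)/A$. For $i=1,2,3$, the vector $\tau_A(\sigma_i^2)$ equals $\nu:=\tau_A(T_4)/6$. Thus $\langle T_2,T_4\rangle=6|\nu|^2$.

By (1) and Proposition 3.2,

$$\mu-|\nu|^2=-\tfrac12\left(|T_2|^2-|\nu|^2\right).$$

After division by $\mu$ this says $\binom{n-2}2+2=\frac12\binom{n-4}2$, which is false.

**Closed genus two.** The quotient of a CAT(0) group by a finite normal subgroup acts geometrically on the fixed set of that subgroup. By Birman–Hilden, the quotient of $\mathrm{Mod}(S_{2,0})$ by the hyperelliptic involution is $\mathrm{Mod}(S_{0,6})$. So $\mathrm{Mod}(S_{2,0})$ is not CAT(0).

**The remaining cases.** Suppose $\mathrm{Mod}(S_{g,n})$ is CAT(0). Then so is its finite-index subgroup $\mathrm{PMod}(S_{g,n})$. Apply Fact 2.1 to a Dehn twist. A nonseparating curve shows that $\mathrm{PMod}(S_{g-1,n+2})$ is CAT(0). A curve enclosing two punctures shows that $\mathrm{PMod}(S_{g,n-1})$ is CAT(0).

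In every remaining case these operations lead to $S_{1,3}$, contrary to Proposition 5.2. This proves Theorem C. ∎

**Proof of Corollary D.** The CAT(0) group $\bar B_4$ has index five in $\mathrm{Mod}(S_{0,5})$, which is not CAT(0).

For a torsion-free example, take a torsion-free extension

$$1\to\mathbb Z^k\to Q\to\mathrm{Sym}(5)\to1,$$

which exists by [AK]. Let $H\le\mathrm{Mod}(S_{0,5})\times Q$ consist of the pairs with the same image in $\mathrm{Sym}(5)$.

A torsion element of $H$ has trivial second coordinate. Its first coordinate therefore lies in the torsion-free group $P$, so $H$ is torsion-free. Also $H$ contains the CAT(0) group $P\times\mathbb Z^k$ with finite index. If $H$ were CAT(0), then by Fact 2.1 so would be $H/\mathbb Z^k\cong\mathrm{Mod}(S_{0,5})$. ∎
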